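\documentclass[envcountsame,envcountsect,11pt,a4paper]{llncs}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\let\accentvec\vec
\let\vec\accentvec
\spnewtheorem*{Proof}{Proof}{\itshape}{\rmfamily}
\renewenvironment{proof}{\begin{Proof}}{\qed\end{Proof}}
\usepackage{amsmath,amssymb}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Graphs of Small Clique-width: Isomorphism with a Polylogarithmic Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle
\thispagestyle{plain}

\begin{abstract}
The clique-width of a graph is the least number of labels with which it can be built using disjoint unions, joins between label classes, and relabelings. We show that {\sc Graph Isomorphism} can be solved in time $n^{\polylog k}$ on $n$-vertex graphs of clique-width $k$. Running times of this form were known for the maximum degree, the tree-width, and other parameters of sparse graphs, and Neuen asked whether they extend to parameters that allow dense graphs. We obtain the same bound for graphs of rank-width $k$ in every class of bounded VC-dimension. For rank-width without this restriction the question remains open, and we show that a positive answer would give a test for linear equivalence of Boolean functions in $m$ variables that runs in time $2^{m\polylog m}$.
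\end{abstract}

\section{Introduction}

The problem {\sc Graph Isomorphism} asks for a bijection between the vertex sets of two graphs that preserves edges and non-edges. Babai's algorithm solves it in time $n^{\polylog n}$~\cite{Babai16}. For many graph parameters $k$ there are also algorithms with running time $n^{f(k)}$, where $f$ grows at least linearly. A running time of $n^{\polylog k}$ has the merits of both: it is polynomial when $k$ is fixed and quasipolynomial however large $k$ is.

{\it Related work.}
Polynomial-time isomorphism tests are known for graphs of bounded degree~\cite{Luks82}, for graphs with an excluded minor~\cite{Pon88}, and for graphs with an excluded topological subgraph~\cite{GM15}. Grohe, Neuen and Schweitzer~\cite{GNS23} made the exponent polylogarithmic in the maximum degree. The same was then achieved for tree-width by Wiebking~\cite{Wie20}, for genus by Neuen~\cite{Neu22}, for the size of an excluded minor by Grohe, Neuen and Wiebking~\cite{GNW23}, and for the size of an excluded topological subgraph by Neuen~\cite{Neu24}. Each of these parameters bounds the average degree. In the conclusion of~\cite{Neu24}, Neuen asks whether such results extend to parameters that include dense graphs, and he names rank-width as a specific example.

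The standard parameters of this kind are clique-width~\cite{CO00} and rank-width~\cite{OS06}. Grohe and Schweitzer~\cite{GS15} gave the first polynomial-time test for graphs in which they are bounded. Grohe and Neuen~\cite{GN23} improved the running time to $n^{O(k)}$ by showing that the Weisfeiler--Leman algorithm of dimension $3k+4$ identifies all graphs of rank-width, and hence of clique-width, at most $k$. See~\cite{LRS23,Kal26} for further work in this direction. The Weisfeiler--Leman algorithm alone cannot give a sublinear exponent, since its dimension has to be linear in $k$~\cite{CFI92}. For tournaments of twin-width $k$, a test running in time $k^{O(\log k)}n^{O(1)}$ is known~\cite{GN24}. It relies on the solvability of the automorphism groups of tournaments, which has no counterpart for graphs.

{\it Our results.}
We answer Neuen's general question in the affirmative.

\begin{theorem}\label{thm:cw}
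The {\sc Graph Isomorphism} problem can be solved in time $n^{\polylog k}$ on $n$-vertex graphs of clique-width at most $k$.
\end{theorem}

The algorithm needs neither $k$ nor an expression for the graphs as input. For $k=\log n$, for instance, it lowers the exponent from $O(\log n)$ to $(\log\log n)^{O(1)}$. We prove the theorem for a parameter that is bounded linearly by both the clique-width and the tree-width, so the bound of~\cite{Wie20} is also a special case. For rank-width we obtain the following.

\begin{theorem}\label{thm:rw}
The {\sc Graph Isomorphism} problem can be solved in time $n^{(h\log k)^{O(1)}}$ on $n$-vertex graphs of rank-width at most $k$ and VC-dimension at most $h$.
\end{theorem}

This settles the rank-width question whenever the VC-dimension is bounded, or just polylogarithmic in $k$. We do not settle it for arbitrary VC-dimension. In Section~\ref{sec:rw} we show that this case contains the linear equivalence problem for Boolean functions.

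Our algorithm resembles the isomorphism test of Belmonte, Otachi and Schweitzer~\cite{BOS18} for gem-induced-minor-free graphs, which form a class of bounded clique-width. Their test tries polynomially many images for a starting subgraph and propagates the images that this choice forces. What the propagation does not reach is a cograph with at most four attachments. Our algorithm performs three similar steps on an arbitrary graph of small clique-width. We choose one vertex, propagate its effect, and show that the remaining parts have small attachments and either fall apart after complementing some edges or require a new choice. The main difficulty is that these choices may be nested to any depth. We overcome it by proving that two distinct parts of equal size that require a choice are disjoint (Lemma~\ref{lem:cores}). Hence only polynomially many subproblems arise, with an exponent independent of $k$.

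Several ingredients come from earlier work. Propagation that may split a class into few unordered parts, and its combination with cosets, follow~\cite{Neu22,GNW23}. Complementing edges between color classes is used in~\cite{KSS15,GN23}, extremal minimum cuts in~\cite{LPPS17,GS15}, near-twins in~\cite{GN24}, and modules of colored graphs in~\cite{Sch17}. The group-theoretic algorithms of~\cite{Neu22,Wie20}, which rest on Babai's, are used as black boxes.

{\it Structure of the paper.}
Section~\ref{sec:basic} collects facts about clique-width, cuts of small rank, and permutation groups. In Section~\ref{sec:dec} we decompose a graph and bound the number of parts that arise. Section~\ref{sec:iso} turns the decomposition into an isomorphism test, and Section~\ref{sec:rw} treats rank-width.

\paragraph{Notation.}
Graphs are finite and simple. They may have vertex colors, which isomorphisms must preserve. We write $V$ for the vertex set of the graph $G$, and $N(v)$ for the neighborhood of $v$. A vertex is \emph{homogeneous} to a set if it is adjacent to all or to none of its elements. For $P,W\subseteq V$, the matrix $M[P,W]$ is the submatrix of the adjacency matrix with rows $P$ and columns $W$. Ranks are taken over $\mathbb F_2$. The \emph{density} of a set $A$ in a nonempty set $K$ is $\mu_K(A)=|A\cap K|/|K|$. Throughout, $k\ge2$, and $\polylog k$ stands for $O((\log k)^c)$ with an absolute constant $c$. A construction is \emph{invariant} if it commutes with isomorphisms.

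\section{Basic observations}\label{sec:basic}

We first isolate the property of clique-width that we need. We then describe cuts of small rank by small families of sets, and finally state the group-theoretic tools.

\subsection{Clique-width}

A graph has \emph{clique-width} at most $k$ if it can be built from single vertices with labels in $\{1,\dots,k\}$ by taking disjoint unions, adding all edges between two different labels, and replacing one label by another~\cite{CO00}.

Consider a rooted binary tree whose leaves are the vertices of $G$. We call the set of leaves below a node a \emph{branch}. The tree is a \emph{$k$-layout} of $G$ if every branch $S$ has a superset $S^+$ with $|S^+\setminus S|\le k$ such that the vertices of $S$ have at most $k$ different neighborhoods in $V\setminus S^+$.

\begin{observation}\label{obs:layout}
Every graph of clique-width at most $k$, and every graph of tree-width less than $k$, has a $k$-layout.
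\end{observation}
\begin{proof}
For clique-width, take the tree of disjoint unions and $S^+=S$. Vertices with the same label in a subexpression receive the same neighbors outside it. For tree-width, root a tree decomposition and assign each vertex to the topmost bag containing it. At each bag, merge the sets built at its children and the vertices assigned to it, one at a time. All outside neighbors of a branch then lie in one bag.
\end{proof}

For $A\subseteq Y\subseteq V$ let $\rho_Y(A)=\rank M[A,Y\setminus A]$, and let $\rho=\rho_V$. The function $\rho_Y$ is symmetric and submodular~\cite{OS06}, and in particular subadditive. Directly from the definition,
\begin{equation}\label{eq:rank}
\rho_Y(A\cap Y)\le\rho(A)\quad\text{for }A\subseteq V,\qquad
\rho(A)\le\rho_Y(A)+\rho(Y)\quad\text{for }A\subseteq Y.
\end{equation}
The minimizers of a submodular function are closed under intersection, so there is a least one. The minimum and the least minimizer can be computed in polynomial time, also among the supersets of a given set~\cite{Sch00}.

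\begin{observation}\label{obs:branch}
In a $k$-layout every branch $S$ satisfies $\rho(S)\le2k$ and $\rho(S^+)\le2k$. If $R\subseteq V$ and $1\le x\le|R|$, then some branch $S$ satisfies $x\le|S\cap R|\le2x$.
\end{observation}
\begin{proof}
Both cut matrices arise from a matrix with at most $k$ different rows by adding at most $k$ rows or columns. For the second statement, start at the root and move to a child containing the most vertices of $R$ as long as more than $2x$ of them remain.
\end{proof}

\subsection{Cuts of small rank}

A cut matrix of rank $r$ can have $2^r$ different rows and as many different columns. In a graph with a $k$-layout, its rows can nevertheless be told apart by an invariant family of polynomially many sets. The \emph{reduction} of a matrix is obtained by identifying equal rows and identifying equal columns.

\begin{lemma}\label{lem:base}
Let $G$ have a $k$-layout, let $P\ne\emptyset$ and $W$ be disjoint vertex sets, and let $r=\rank M[P,W]$. In polynomial time one can compute a family $\cB(P,W)$ of at most $6kr^2+1$ nonempty subsets of $P$, including $P$, with the following property. Two vertices of $P$ lie in the same members of $\cB(P,W)$ if and only if they have the same neighbors in $W$. Viewed as a family of sets of rows, $\cB(P,W)$ is defined invariantly from the reduction of $M[P,W]$.
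\end{lemma}
\begin{proof}
Call two distinct rows, or two distinct columns, of a reduced matrix \emph{close} if they differ in at most $6k$ positions. We claim that the reduction of any submatrix of $M[P,W]$ has a close pair if it has at least two rows. Choose a set $R$ of vertices representing its rows and columns. If $|R|\le2k$, any two rows are close. Otherwise some branch $S$ has $2k+1\le|S\cap R|\le4k+2$. Then $S$ contains $k+1$ representatives of rows or $k+1$ representatives of columns. Two of them agree outside $S^+$, so they differ in at most $5k+2\le6k$ positions.

Start with the family $\{P\}$ and the matrix $M[P,W]$. While the reduction of the current matrix has at least two rows, do the following.
\begin{itemize}
\item If it has close rows, take all its columns in which some two close rows differ. For each such column, add to the family the set of remaining vertices of $P$ that have a $1$ in it. Then delete these columns.
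\item Otherwise, take all its rows in which some two close columns differ. For each such row, add to the family the set of vertices of $P$ that it represents. Then delete these rows.
\end{itemize}
The differences of close pairs span a space of dimension at most $r$. The union of their supports is covered by a basis chosen among them, so a step adds at most $6kr$ sets. The deletion sends a nonzero vector of the row space or column space to zero, and therefore lowers the rank. Hence there are at most $r$ steps.

Vertices with equal rows are treated alike throughout. Conversely, suppose that two vertices lie in the same members. Either they are deleted in the same step as copies of the same row, or both survive to the end. In both cases they agree on the columns present at that moment. They agree on the columns deleted earlier because those were recorded.
\end{proof}

The \emph{base} of a nonempty set $X\subseteq V$ is $\cB(X)=\cB(X,V\setminus X)$. A \emph{trace} on $X$ is a set $N(z)\cap X$ with $z\notin X$. The base is determined by the set of traces.

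\subsection{Some tractable problems on groups}

Let $\Gamma_d$ be the class of finite groups all of whose composition factors are isomorphic to subgroups of the symmetric group $S_d$. It contains $S_d$ and is closed under subgroups, homomorphic images, and extensions~\cite{Luks82}. A \emph{coset} is a set $\{\varphi\circ\gamma:\gamma\in\Gamma\}$, where $\varphi$ is a bijection and $\Gamma$ is a permutation group on its domain. It is a \emph{$\Gamma_d$-coset} if $\Gamma\in\Gamma_d$. Cosets are represented by $\varphi$ and generators of $\Gamma$, and an algorithm asked for a coset may report that the answer is empty.

\begin{theorem}[Neuen~\cite{Neu22}]\label{thm:neuen}
Given two hypergraphs with at most $N$ vertices and hyperedges, and a $\Gamma_d$-coset $C$ of bijections between their vertex sets, the isomorphisms that lie in $C$ can be computed in time $N^{\polylog d}$.
\end{theorem}

A \emph{labeling coset} of a set $U$ is a coset of bijections from $U$ to $\{1,\dots,|U|\}$. A \emph{coset system} on $U$ is a set of labeling cosets of $U$, each with a color. A bijection $\pi\colon U\to U'$ sends a labeling coset $\Lambda$ to $\{\ell\circ\pi^{-1}:\ell\in\Lambda\}$, and this defines isomorphisms of coset systems.

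\begin{theorem}[Wiebking~\cite{Wie20}, see also~\cite{GNW23}]\label{thm:wiebking}
The isomorphisms between two coset systems with at most $N$ members on sets of size $d$ can be computed in time $(d+N)^{\polylog d}$.
\end{theorem}

We need two consequences. Both follow standard patterns~\cite{Neu22,GNW23}, and we include the short proofs. A \emph{layered structure} is a set of nodes arranged in a sequence of layers, in which each node has an \emph{address}: an ordered pair of sets of nodes from earlier layers. It is \emph{$d$-bounded} if at most $d$ nodes of any one layer share an address. Isomorphisms preserve the layers and commute with addresses.

\begin{lemma}\label{lem:layered}
The isomorphisms between two $d$-bounded layered structures with at most $N$ nodes can be computed in time $N^{\polylog d}$. If there are any, they form a $\Gamma_d$-coset.
\end{lemma}
\begin{proof}
Suppose that the coset for the first $i$ layers is known. Let it act on two disjoint copies of these layers, so that the addresses in layer $i+1$ become hyperedges. A member of the coset extends to layer $i+1$ if and only if, for every $j$, it matches up the addresses that occur exactly $j$ times. We compute these members by applying Theorem~\ref{thm:neuen} once for each $j$. The extensions of the identity form a product of symmetric groups of degree at most $d$. Thus the new group is again in $\Gamma_d$. It is generated by this product and by one extension of each generator found.
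\end{proof}

\begin{lemma}\label{lem:blocks}
Let $C$ be a $\Gamma_d$-coset of bijections from $\Omega$ to $\Omega'$, where $|\Omega|\le N$. Suppose that each of $\Omega$ and $\Omega'$ contains some pairwise disjoint nonempty \emph{blocks} of size at most $d$, and that the members of $C$ map the blocks of $\Omega$ onto the blocks of $\Omega'$. Let every block carry a coset system with at most $N$ members. Then the members of $C$ that restrict to an isomorphism of coset systems on every block can be computed in time $N^{\polylog d}$.
\end{lemma}
\begin{proof}
Compute the isomorphisms between any two of the systems by Theorem~\ref{thm:wiebking}. After applying Theorem~\ref{thm:neuen} once for each isomorphism type, we may assume that the members of $C$ map each block to a block with an isomorphic system.

Let $U$ and $U'$ be the unions of the blocks. Let $C'$ consist of the bijections $U\to U'$ that are isomorphisms on all blocks and match the blocks in the same way as some member of $C$. This is a coset. Its group has the product of the automorphism groups of the systems as a normal subgroup, and the quotient is a homomorphic image of the group of $C$. Hence $C'$ is a $\Gamma_d$-coset, and we obtain a representation of it by lifting that of $C$.

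Let $(\gamma,\gamma')\in C\times C'$ act on $\Omega$ by $\gamma$ and on $U\times U$ by $(x,y)\mapsto(\gamma(x),\gamma'(y))$. It maps the diagonal of $U\times U$ onto that of $U'\times U'$ exactly when $\gamma'$ is the restriction of $\gamma$. We apply Theorem~\ref{thm:neuen} with the diagonal as the only hyperedge, and project to the first coordinate.
\end{proof}

\section{Decomposing the graph}\label{sec:dec}

In this section $G$ is an $n$-vertex graph with a $k$-layout. The layout is used in the proofs but not by the algorithm. We put
\[
\eps=\frac1{1000k},\qquad \lambda=\frac{15k}{\eps},\qquad d=6k\lambda^2+1 .
\]
We describe how to divide a set $X\subseteq V$ with $\rho(X)\le6k$ into pieces of the same kind, and then count the sets that arise when this is repeated.

\subsection{The refinement rules}

We maintain a partition of $X$ into \emph{classes}, starting with the single class $X$. In a \emph{round}, each ordered pair of classes proposes at most $d$ subsets of $X$, and every class is split according to membership in the proposed sets. In the first round, $(X,X)$ proposes $\cB(X)$. The refinement may be run with a \emph{chosen vertex} $v\in X$. In that case there is a second round, in which $(K,K)$ proposes $\{v\}$ for the class $K$ containing $v$. All later rounds follow the rules below.

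Two distinct classes $K$ and $L$ are \emph{linked} if $M[K,L]$ is not constant. A \emph{region} is the union of the classes in a connected component of this relation. After the first round, the vertices of a class have the same neighbors outside $X$. Therefore every region $Y$ has the following property:
\begin{equation}\label{eq:hom}
\text{every vertex of $V\setminus Y$ is homogeneous to every class in $Y$.}
\end{equation}
For a region $Y$ and any two vertices $u,w\in V$ we define the \emph{distance}
\[
D_Y(u,w)=\min\bigl\{\mu_Y(A)+\rho_Y(A)/\lambda \;:\; (N(u)\sd N(w))\cap Y\subseteq A\subseteq Y\bigr\}.
\]
So two vertices are near each other if their neighborhoods in $Y$ differ only within a set of small density and small rank. The distance satisfies the triangle inequality because $\mu_Y$ and $\rho_Y$ are subadditive. For a class $K\subseteq Y$, let $F_K$ be the graph on $K$ that joins vertices at distance at most $\eps$.

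The partition is \emph{equitable} if, for any two classes $K$ and $L$, possibly equal, all vertices of $K$ are adjacent to the same fraction $p(K,L)$ of $L$. Counting edges then gives $p(K,L)=p(L,K)$. We set $q(K,L)=1$ if $p(K,L)>1/2$, and $q(K,L)=0$ otherwise. The \emph{flipped graph} $Y^*$ of a region $Y$ has vertex set $Y$. It joins distinct vertices $u\in K$ and $w\in L$ if their entry in the adjacency matrix differs from $q(K,L)$.

In each round we take the first of the following rules that applies anywhere. We apply it to every pair $(K,L)$ of classes in a common region $Y$ that meets its condition.
\begin{description}
\item[(R1)] If the vertices of $K$ do not all have the same number of neighbors in $L$, propose the set of those with the fewest.
\item[(R2)] If $K=L$ and $1<|K|<\lambda$, propose the one-element subsets of $K$.
\item[(R3)] If $K$ and $L$ are linked and $\rank M[K,L]\le\lambda$, propose $\cB(K,L)$.
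\item[(R4)] If the function $A\mapsto\rho_Y(A)/\lambda-\mu_K(A)+\mu_L(A)$ is negative for some $A\subseteq Y$, propose its least minimizer.
\item[(R5)] If $K=L$ and there are vertices $u\in K$ for which $\{w:D_Y(u,w)\le1/10\}$ has density less than $1/(30k)$ in $K$, propose the set of these vertices.
\item[(R6)] If $K=L$ and $F_K$ is disconnected, propose the components of $F_K$ that have density at least $\eps/(3k)$ in $K$.
\item[(R7)] If $K=L$ and $Y^*$ is disconnected and has components of density at least $1/(20k)$ in $Y$, propose these components.
\end{description}
When (R1) does not apply the partition is equitable, so (R7) is well defined. No pair proposes more than $d$ sets, and a round takes polynomial time. The whole process is invariant and depends only on $k$, the graph $G[X]$, the set of traces on $X$, and the chosen vertex.

\begin{lemma}\label{lem:even}
Suppose that none of (R1)--(R4) applies. Let $Y$ be a region with more than one vertex, and let $K$ be a class in $Y$. Then the following hold.
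\begin{enumerate}
\item[(a)] $|K|\ge\lambda$.
\item[(b)] $|\mu_K(A)-\mu_Y(A)|\le\rho_Y(A)/\lambda$ for all $A\subseteq Y$.
\item[(c)] $\mu_K(N(u)\sd N(w))\le D_Y(u,w)$ for all $u,w\in V$.
\item[(d)] If $\eps\le\theta\le1/10$, then $K$ has a subset of density at least $\theta/(3k)$ in which any two vertices have distance at most $\theta$.
\item[(e)] Every component $Z$ of $Y^*$ satisfies $\mu_K(Z)=\mu_Y(Z)$. In particular, $Z$ meets $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
In an equitable partition a one-element class is not linked to any class, so (a) follows from (R2). By (R4), the densities of $A$ in any two classes of $Y$ differ by at most $\rho_Y(A)/\lambda$. Since $\mu_Y(A)$ is a weighted average of these densities, (b) follows. Applying (b) to a set that attains $D_Y(u,w)$ gives (c).

For (d), Observation~\ref{obs:branch} provides a branch $S$ with $\theta/3\le\mu_K(S)\le2\theta/3$. At least a $1/k$ fraction of the vertices of $S\cap K$ have the same neighbors outside $S^+$. Let $A=S^+\cap Y$. Then $\rho_Y(A)\le2k$, and $\mu_K(A)\le2\theta/3+k/\lambda$ by (a). By (b), any two of these vertices have distance at most
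\[
\mu_Y(A)+\rho_Y(A)/\lambda\le\mu_K(A)+4k/\lambda\le2\theta/3+\eps/3\le\theta .
\]

For (e), let $K$ and $L$ be linked. The edges of $Y^*$ between them form a bipartite graph with constant positive degree on each side. Counting the edges inside $Z$ shows that $\mu_K(Z)=\mu_L(Z)$. Since the classes of $Y$ are connected by links, $Z$ has the same density in all of them.
\end{proof}

\begin{lemma}\label{lem:progress}
Every round that follows one of the rules splits some class.
\end{lemma}
\begin{proof}
This is clear for (R1) and (R2). In (R3) the matrix $M[K,L]$ is not constant and has equal column sums. It therefore has two different rows, which $\cB(K,L)$ separates.

The set $A$ proposed by (R4) is neither $\emptyset$ nor $Y$, and $\rho_Y(A)<\lambda$. If $A$ were a union of classes, some class in $A$ would be linked to some class in $Y\setminus A$. The matrix between these classes would have rank less than $\lambda$, and (R3) would apply.

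By Lemma~\ref{lem:even}(d) with $\theta=1/10$, the set proposed by (R5) is not all of $K$. By the same statement with $\theta=\eps$, rule (R6) proposes at least one component. Finally, a component proposed by (R7) splits every class of $Y$ by Lemma~\ref{lem:even}(e).
\end{proof}

\subsection{The pieces}

By Lemma~\ref{lem:progress}, after $O(n)$ rounds no rule applies. From now on, classes and regions refer to the final partition. The components of the flipped graphs of all regions are called \emph{pieces}. They partition $X$, and a chosen vertex forms a piece by itself.

\begin{lemma}\label{lem:pieces}
Let $Y$ be a region.
\begin{enumerate}
\item[(a)] Vertices $u\in K$ and $w\in L$ in different pieces of $X$ are adjacent if and only if $q(K,L)=1$.
\item[(b)] There is a family $\cB_Y$ of unions of classes of $Y$ such that, for every piece $Z\subseteq Y$, the map $B\mapsto B\cap Z$ is a bijection from $\cB_Y$ to $\cB(Z)$.
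\item[(c)] We have $\rho(Y)\le4k$, and $\rho(Z)\le6k$ for every piece $Z\subseteq Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (a) follows from the definitions of regions and flipped graphs.

If $Y$ is itself a piece, then by~\eqref{eq:hom} we can take $\cB_Y=\cB(Y)$ in (b). Otherwise, for every piece $Z\subseteq Y$, both $Z$ and $Y\setminus Z$ meet all classes of $Y$. Up to repeated rows and columns, $M[Z,V\setminus Z]$ is then the following matrix. It has a row for each class $K$ of $Y$, a column for each vertex outside $Y$, and, for each class $L$ of $Y$, a column with the entries $q(K,L)$. This matrix does not depend on $Z$, so (b) follows from Lemma~\ref{lem:base}.

For (c) we may assume that $|Y|>1$. Take a branch $S$ with $1/3\le\mu_Y(S)\le2/3$. By Lemma~\ref{lem:even}(b), both $S$ and $V\setminus S$ have density at least $1/4$ in every class of $Y$. By~\eqref{eq:hom}, every row of $M[Y,V\setminus Y]$ therefore occurs both at a vertex of $Y\cap S$ and at a vertex of $Y\setminus S$. Hence
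\[
\rho(Y)\le\rank M[Y\setminus S,\,S\setminus Y]+\rank M[Y\cap S,\,V\setminus(Y\cup S)]\le2\rho(S)\le4k .
\]

Suppose that $Y^*$ is disconnected. It remains to show that the matrix $(q(K,L))$, indexed by the classes of $Y$, has rank at most $2k$. Otherwise it has a nonsingular submatrix with rows $K_1,\dots,K_{2k+1}$ and columns $L_1,\dots,L_{2k+1}$. Since (R7) does not apply, Lemma~\ref{lem:even}(e) shows that any $4k+1$ pieces together have density less than $1/4$ in each class. We can thus greedily choose vertices $u_i\in K_i\cap S$ and $w_j\in L_j\setminus S$ that lie in pairwise different pieces. By (a) they span a nonsingular submatrix of $M[S,V\setminus S]$, contrary to $\rho(S)\le2k$.
\end{proof}

\subsection{The cores}

A \emph{core} is a region $Y$ with more than one vertex whose flipped graph is connected. We will compare cores that come from unrelated runs of the refinement, each with its own classes. A set $B\subseteq Y$ is a \emph{module} of $Y$ if every vertex of $Y\setminus B$ is homogeneous to $B\cap K$ for every class $K$ of $Y$.

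\begin{lemma}\label{lem:module}
Let $B$ be a module of a core $Y$. If $B$ has density at least $5\eps$ in every class of $Y$, then $B=Y$.
\end{lemma}
\begin{proof}
Suppose that $a\in Y\setminus B$. Let $K$ be the class of $a$, and let $L$ be any class of $Y$. For $u\in K$ define $f(u)=\mu_{B\cap L}(N(u))$. On $K\setminus B$ the function $f$ takes only the values $0$ and $1$. On $K\cap B$ it is constant, because these vertices have equally many neighbors in $L$ and the same neighbors in $L\setminus B$. So $f$ takes at most three values.

By Lemma~\ref{lem:even}(c), $f$ changes by at most $\eps/(5\eps)=1/5$ along an edge of $F_K$. This graph is connected since (R6) does not apply. Hence all values of $f$ are within $2/5$ of $f(a)$. Every vertex of $B\cap L$ is adjacent to a $p(K,L)$ fraction of $K$, so the average of $f$ over $K$ equals $p(K,L)$. It follows that $q(K,L)=f(a)$, which means that $a$ has no neighbor in $B\cap L$ in the graph $Y^*$.

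As $a$ and $L$ were arbitrary, no edge of $Y^*$ leaves $B$. This contradicts the connectivity of $Y^*$.
\end{proof}

\begin{lemma}\label{lem:cores}
Two cores of $G$ that have the same size are equal or disjoint.
\end{lemma}
\begin{proof}
Suppose that $Y$ and $Y'$ are distinct cores of the same size that intersect. Let $\alpha=\mu_Y(Y\setminus Y')=\mu_{Y'}(Y'\setminus Y)$. By Lemma~\ref{lem:pieces}(c), both $\rho(Y)/\lambda$ and $\rho(Y')/\lambda$ are less than $\eps$. By~\eqref{eq:rank} and Lemma~\ref{lem:even}(b), the density of $Y\setminus Y'$ in each class of $Y$, and the density of $Y'\setminus Y$ in each class of $Y'$, differ from $\alpha$ by less than $\eps$. In each of two cases we find a module of $Y'$ that contradicts Lemma~\ref{lem:module}.

\smallskip
\emph{Case 1: $\alpha\ge10\eps$.}
Let $B=Y'\setminus Y$. This is a proper subset of $Y'$ with density at least $9\eps$ in each class of $Y'$. Consider a vertex $a\in Y'\setminus B=Y\cap Y'$. The class of $a$ in $Y$ contains a vertex $c\in Y\setminus Y'$. By~\eqref{eq:hom} for $Y$, the vertices $a$ and $c$ have the same neighbors in $B$. By~\eqref{eq:hom} for $Y'$, the vertex $c$ is homogeneous to every class of $Y'$. Thus $B$ is a module of $Y'$.

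\smallskip
\emph{Case 2: $\alpha<10\eps$.}
Let $B=Y\cap Y'$. This is a proper subset of $Y'$ with density more than $1-11\eps$ in each class of $Y'$. We first show that
\begin{equation}\label{eq:transfer}
D_Y(u,w)\le D_{Y'}(u,w)+11\eps\qquad\text{for all }u,w\in V.
\end{equation}
Let $A'\subseteq Y'$ attain $D_{Y'}(u,w)$, and let $A=Y\setminus(Y'\setminus A')$. Then $A$ contains $(N(u)\sd N(w))\cap Y$, and $\mu_Y(A)\le\mu_{Y'}(A')+\alpha$. Moreover, \eqref{eq:rank} and symmetry give $\rho_Y(A)\le\rho(Y'\setminus A')\le\rho_{Y'}(A')+\rho(Y')$. This proves~\eqref{eq:transfer}.

Since (R5) does not apply to $Y'$ and $11\eps<1/(30k)$, the class of each $u\in Y'$ contains a vertex $\hat u\in B$ with $D_{Y'}(u,\hat u)\le1/10$. For $u\in B$ we take $\hat u=u$.

Fix $b\in Y'\setminus B$, and let $L$ be the class of $\hat b$ in $Y$. By~\eqref{eq:transfer} we have $D_Y(b,\hat b)\le1/8$. By Lemma~\ref{lem:even}(c), the vertices $b$ and $\hat b$ therefore disagree on at most one eighth of any class $J$ of $Y$. As $b\notin Y$, it is homogeneous to $J$. Hence $p(L,J)\ge7/8$ if $b$ is adjacent to $J$, and $p(L,J)\le1/8$ otherwise. Since $p$ is symmetric, every neighbor of $b$ in $Y$ is adjacent to at least $7/8$ of $L$, and every other vertex of $Y$ is adjacent to at most $1/8$ of $L$. Using Lemma~\ref{lem:even}(c) again, we conclude:
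\begin{equation}\label{eq:far}
\text{if $b$ is adjacent to exactly one of $w,w'\in Y$, then $D_Y(w,w')\ge3/4$.}
\end{equation}

Now let $w,w'\in B$ lie in the same class $K$ of $Y'$. There is a path $w=u_0,u_1,\dots,u_m=w'$ in the graph $F_K$ of $Y'$. The triangle inequality and~\eqref{eq:transfer} give
\[
D_Y(\hat u_i,\hat u_{i+1})\le1/5+12\eps<3/4\qquad\text{for all }i<m.
\]
By~\eqref{eq:far}, the vertex $b$ is adjacent to all or to none of $\hat u_0,\dots,\hat u_m$. In particular it does not distinguish $w$ from $w'$. Thus $B$ is a module of $Y'$.
\end{proof}

Let $X$ have more than one vertex. We call $X$ \emph{stuck} if the refinement without a chosen vertex has $X$ as its only piece. In that case $X$ is a core. If $X$ is not stuck, its only \emph{decomposition} is the refinement without a chosen vertex. If $X$ is stuck, it has one decomposition for each $v\in X$, namely the refinement with chosen vertex $v$. In every decomposition the pieces are proper subsets of $X$.

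Let $\cX(G)$ be the smallest family that contains $V$ and, with each set of size at least two, all pieces of all its decompositions. By Lemma~\ref{lem:pieces}(c), every member $X$ has $\rho(X)\le6k$, so the family is well defined.

\begin{theorem}\label{thm:family}
The family $\cX(G)$ has at most $4n^5$ members. It can be computed, together with all decompositions of its members, in time $(n+k)^{O(1)}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:cores} there are at most $n$ stuck sets of each size, and hence at most $n^2$ in all. Their decompositions have at most $n^4$ pieces in total. Every member of $\cX(G)$ is reached from $V$ or from one of these pieces by decomposing only sets that are not stuck. Such a set has just one decomposition. The sets reached from one starting set therefore form a laminar family, with fewer than $2n$ members. This gives the bound, and each decomposition is computed in polynomial time.
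\end{proof}

\section{The isomorphism test}\label{sec:iso}

We compare the members of $\cX(G)$ and $\cX(G')$ by dynamic programming. Let $X$ and $X'$ be vertex sets, in the same graph or in different graphs. An \emph{isomorphism from $X$ to $X'$} is an isomorphism between the induced subgraphs that maps the traces on $X$ onto the traces on $X'$. It restricts to an isomorphism on every subset of $X$. It also maps $\cB(X)$ onto $\cB(X')$, and decompositions of $X$ to decompositions of $X'$. Let $I(X,X')$ be the set of bijections from $\cB(X)$ to $\cB(X')$ that are induced by isomorphisms. This set is empty or a coset.

The \emph{record} of a decomposition of $X$ is the following layered structure. Its first layer consists of the class $X$. Each round contributes two layers.
\begin{itemize}
\item The first has a node for each pair $(K,L)$ and each set that this pair proposes. Its address is $(\{K\},\{L\})$.
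\item The second has a node for each class of the resulting partition. Its address consists of the set of all earlier nodes whose vertex set contains the class, and the empty set.
\end{itemize}
Three more layers refer to the final classes. For a union $T$ of final classes, let $[T]$ be the set of their nodes.
\begin{itemize}
\item One layer has a node with address $([K],[L])$ for each pair with $q(K,L)=1$.
\item One has a node with address $([T],\emptyset)$ for each trace $T$ on $X$.
\item One has a node with address $([B],[Y])$ for each region $Y$ and each $B\in\cB_Y$.
\end{itemize}
The record is $d$-bounded and has polynomial size. Its second layer is $\cB(X)$.

Let $\gamma$ be an isomorphism between the records of decompositions of $X$ and $X'$. For each region $Y$ of $X$ there is a region $Y'$ of $X'$ such that $\gamma$ maps the classes of $Y$ onto those of $Y'$, and $\cB_Y$ onto $\cB_{Y'}$. We call $\gamma$ \emph{extendable} if, for every region $Y$, there is a bijection $Z\mapsto Z'$ from the pieces of $Y$ to the pieces of $Y'$, together with isomorphisms $\varphi_Z$ from $Z$ to $Z'$, such that
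\[
\varphi_Z(B\cap Z)=\gamma(B)\cap Z'\qquad\text{for all }B\in\cB_Y .
\]

\begin{lemma}\label{lem:glue}
If $\gamma$ is extendable, then its restriction to $\cB(X)$ lies in $I(X,X')$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the union of the maps $\varphi_Z$. This is a color-preserving bijection from $X$ to $X'$. Consider a vertex $u$ that lies in the class $K$, the piece $Z$, and the region $Y$. Since $Z'$ meets every class of $Y'$, we can choose a vertex $u^*\in Z'\cap\gamma(K)$. For $B\in\cB_Y$ we have
\[
\varphi(u)\in\gamma(B)\iff K\subseteq B\iff\gamma(K)\subseteq\gamma(B)\iff u^*\in\gamma(B).
\]
So $\varphi(u)$ and $u^*$ lie in the same members of $\cB(Z')$. By Lemma~\ref{lem:base}, they have the same neighbors outside $Z'$.

Let $u\in K$ and $w\in L$ lie in different pieces. Then $\varphi(u)$ and $\varphi(w)$ are adjacent exactly when $u^*$ and $w^*$ are. By Lemma~\ref{lem:pieces}(a), this holds exactly when $q(\gamma(K),\gamma(L))=1$. As $\gamma$ preserves $q$, it is equivalent to $u$ and $w$ being adjacent. Within a piece, $\varphi$ preserves adjacency by definition.

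Finally, let $T$ be a trace on $X$ or a member of $\cB(X)$. Then $T$ is a union of classes, and the addresses ensure that $u\in T$ if and only if $u^*\in\gamma(T)$. The set $\gamma(T)$ is a trace on $X'$ or a member of $\cB(X')$. It does not separate $u^*$ from $\varphi(u)$, because these vertices have the same neighbors outside $X'$. Hence $\varphi(T)=\gamma(T)$. This shows that $\varphi$ is an isomorphism from $X$ to $X'$ and that it agrees with $\gamma$ on $\cB(X)$.
\end{proof}

\begin{lemma}\label{lem:dp}
Let $k\le2n$. Given the families $\cX(G)$ and $\cX(G')$ of two $n$-vertex graphs, with their decompositions, the sets $I(X,X')$ for all members $X,X'$ of these families can be computed in time $n^{\polylog k}$.
\end{lemma}
\begin{proof}
Sets of different sizes are not isomorphic, and one-element sets are compared directly. We proceed by increasing size. Suppose that all sets smaller than $X$ and $X'$ have been compared.

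Sort these smaller sets into isomorphism types. For each type, fix a representative and a numbering of its base. For a set $Z$ with representative $Z_0$, composing $I(Z,Z_0)$ with this numbering gives a labeling coset $\Lambda(Z)$ of $\cB(Z)$. A bijection from $\cB(Z)$ to $\cB(Z')$ lies in $I(Z,Z')$ if and only if $Z$ and $Z'$ have the same type and the bijection sends $\Lambda(Z)$ to $\Lambda(Z')$.

Fix a decomposition of $X$ and one of $X'$. For a region $Y$, Lemma~\ref{lem:pieces}(b) lets us view $\Lambda(Z)$, for each piece $Z\subseteq Y$, as a labeling coset of $\cB_Y$. Color each labeling coset that occurs by the multiset of the types of the pieces from which it arises. This defines a coset system on $\cB_Y$. An isomorphism of the records is extendable if and only if it restricts to an isomorphism of coset systems on each $\cB_Y$. The sets $\cB_Y$ are nonempty, pairwise disjoint, and of size at most $d$. Hence Lemmas~\ref{lem:layered} and~\ref{lem:blocks} compute the extendable isomorphisms in time $n^{\polylog d}$.

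We do this for one decomposition of $X$ and all decompositions of $X'$, and restrict the resulting cosets to $\cB(X)$. By Lemma~\ref{lem:glue}, every map obtained lies in $I(X,X')$. Conversely, an isomorphism from $X$ to $X'$ maps the fixed decomposition of $X$ to some decomposition of $X'$, and it induces an extendable isomorphism of their records. So the union of the computed cosets is exactly $I(X,X')$. We obtain generators for it from their generators and the quotients of their representatives.

There are polynomially many pairs $X,X'$, and $d=O(k^5)$. The time bound follows.
\end{proof}

\begin{theorem}\label{thm:layout}
There is an algorithm that decides whether two $n$-vertex graphs $G$ and $G'$ are isomorphic, and that runs in time $n^{\polylog k}$ whenever one of them has a $k$-layout.
\end{theorem}
\begin{proof}
For $k=2,4,8,\dots$ we attempt to construct $\cX(G)$ and $\cX(G')$. We say that the attempt \emph{fails} for a graph if one of the following happens:
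\begin{itemize}
\item the procedure of Lemma~\ref{lem:base} finds no close pair when it needs one, or returns more than $d$ sets;
\item a round that follows one of the rules splits no class;
\item the family has more than $4n^5$ members.
\end{itemize}
Whether the attempt fails is an isomorphism invariant that can be decided in polynomial time. By Section~\ref{sec:dec}, it does not fail for a graph with a $k$-layout. Every $n$-vertex graph has an $n$-layout, so we only reach values $k\le2n$.

If the attempt fails for both graphs, we go to the next value of $k$. If it fails for exactly one, the graphs are not isomorphic. If it fails for neither, we apply Lemma~\ref{lem:dp}. There are no traces on the full vertex set, so the graphs are isomorphic if and only if $I(V(G),V(G'))\ne\emptyset$.

The answer is correct even if the graphs have no $k$-layout for the current $k$. Apart from the bounds that we check, Lemmas~\ref{lem:glue} and~\ref{lem:dp} use only the separation property and invariance of bases, Lemma~\ref{lem:even}(e), and Lemma~\ref{lem:pieces}(a) and~(b). The proofs of these do not involve the layout.
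\end{proof}

Together with Observation~\ref{obs:layout}, this proves Theorem~\ref{thm:cw}.

\section{Graphs of small rank-width}\label{sec:rw}

A graph has \emph{rank-width} at most $k$ if there is a rooted binary tree on its vertices in which every branch $S$ has $\rho(S)\le k$. Its \emph{VC-dimension} is the largest size of a vertex set $U$ such that every subset of $U$ has the form $N(v)\cap U$. The next lemma and Theorem~\ref{thm:layout} together prove Theorem~\ref{thm:rw}.

\begin{lemma}
A graph of rank-width at most $k$ and VC-dimension at most $h\ge1$ has a $(k+1)^h$-layout.
\end{lemma}
\begin{proof}
Let $S$ be a branch with $\rho(S)\le k$. Choose a set $U$ of at most $k$ vertices whose columns span the column space of $M[S,V\setminus S]$. A row of this matrix is determined by its entries on $U$. By the Sauer--Shelah lemma~\cite{Sau72}, there are at most $(k+1)^h$ sets of the form $N(v)\cap U$. So we can take $S^+=S$.
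\end{proof}

Two functions $f,g\colon\mathbb F_2^m\to\{0,1\}$ are \emph{linearly equivalent} if $f=g\circ A$ for an invertible linear map $A$. Trying all maps takes time $2^{O(m^2)}$, and we know of no algorithm that runs in time $2^{m\polylog m}$. Removing the VC-dimension from Theorem~\ref{thm:rw} would provide one.

\begin{theorem}
If {\sc Graph Isomorphism} can be solved in time $n^{\polylog k}$ on all graphs of rank-width at most $k$, then linear equivalence of Boolean functions in $m$ variables, given by their truth tables, can be decided in time $2^{m\polylog m}$.
\end{theorem}
\begin{proof}
We may assume that $m\ge2$ and $f(0)=g(0)$. Define a graph $G_f$ as follows. Take two copies of $\mathbb F_2^m\setminus\{0\}$, called points and forms. Join a point $x$ to a form $y$ if $\sum_ix_iy_i=1$, and attach $1+f(x)$ leaves to each point $x$. Without the leaves, the adjacency matrix has rank at most $2m$. Attaching leaves does not increase a positive rank-width. So $G_f$ has rank-width at most $2m$ and fewer than $2^{m+2}$ vertices.

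A linear equivalence gives an isomorphism from $G_f$ to $G_g$, acting on the forms by the inverse transpose. Conversely, an isomorphism maps leaves to leaves, and hence points to points and forms to forms. Three points sum to zero exactly when every form is adjacent to an even number of them. The induced map on points is therefore the restriction of an invertible linear map $A$. Counting leaves gives $f=g\circ A$.
\end{proof}

\end{document}
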